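# Asymptotic stability of every harmonic map from the plane to the sphere, and the sharp decay threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every nonconstant finite-energy harmonic map $\mathbb R^2\to S^2$ is asymptotically stable in $H^1$, with no restriction on degree and no symmetry assumption. This holds for the harmonic map flow and for the Landau–Lifshitz–Gilbert equation with any positive damping. In every degree, $|x|^{-1}$ is the threshold decay rate for the perturbation. At this threshold, in degree one, we prove orbital asymptotic stability with an explicit formula for the scale and phase.

## 1. Introduction

Fix $\alpha>0$ and $\beta\in\mathbb R$. We study maps $u(t):\mathbb R^2\to S^2$ solving
$$u_t=\alpha\tau+\beta\,\tau\times u,\qquad \tau=\Delta u+|\nabla u|^2u,\qquad u(0)=u_0. \tag{1.1}$$
The harmonic map flow is the case $\alpha=1$, $\beta=0$.

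Write $z=x_1+ix_2$ and $\langle x\rangle=(1+|x|^2)^{1/2}$. Identify $\mathbb R^3$ with $\mathbb C\times\mathbb R$, and write $g^h=g^1+ig^2$ for $g\in\mathbb R^3$. Let
$$\Sigma(y)=\frac{(2\bar y,\,1-|y|^2)}{1+|y|^2},\qquad y\in\mathbb C\cup\{\infty\}.$$
For $k\ge1$, let $\mathcal M_k$ be the set of maps $\Sigma(P/S)$, where $P,S$ are coprime polynomials in $z$, $S$ is monic of degree $k$, and $\deg P<k$. By the classical classification, every nonconstant finite-energy harmonic map lies in some $\mathcal M_k$ after a rotation of the target and possibly a reflection of the domain. These operations preserve (1.1) and all norms below.

The *residue* $p(U)\in\mathbb C$ of $U\in\mathcal M_k$ is defined by
$$U^h=2p(U)/\bar z+O(|z|^{-2})\quad\text{as }z\to\infty .$$
The elements of $\mathcal M_1$ are $W_{p,\xi}=\Sigma(\bar p/(z-\xi))$, with scale $|p|$, rotation angle $\arg p$ and centre $\xi$. We put $W=W_{1,0}=(2z,|z|^2-1)/(1+|z|^2)$.

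### Known results

Without symmetry, the best result we know is due to Dávila and Van Steirteghem [DV]. They treat the harmonic map flow near $W$, assuming that
$$\sup_x\,\langle x\rangle^{2d}\big(|v_0|+|\nabla v_0|\big),\qquad v_0=u_0-W, \tag{1.2}$$
is small for some $d>\frac12$. They prove that the solution is global and that $u(t)-W_{p(t),\xi(t)}=O(t^{-\sigma})$ in $L^\infty\cap\dot H^1$ for some $\sigma>0$, with convergent parameters.

The following results assume $k$-equivariance.

- For $k\ge3$, asymptotic stability holds in the energy space [GKT, GGT, GNT].
- For the corotational heat flow with $k=2$, the scale is governed by the tail of the data [GNT].
- Corotational heat flows are classified in [KM] for $k\ge3$ and in [JK] for $k=2$.
- For $k=1$, particular solutions with growing, bounded or shrinking scale are constructed in [WZZ].
- For Schrödinger maps ($\alpha=0$) with $k=1$, Bejenaru and Tataru [BT] prove stability in a space between $H^1$ and $\dot H^1$, and instability in $\dot H^1$.

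### New results

Let $\|\cdot\|$ be the norm of $L^2(\mathbb R^2)$, and let $\|w\|_{\mathcal H}=\|\nabla w\|+\|w\|_{L^2(B_1)}$ be the energy norm. For $j\ge0$ put $R_j=\exp(2^j)$ and $\mu_j(w)=2^{-j/2}\|w\|_{L^2(B_{R_j})}$. Define
$$\|w\|_X=\|\nabla w\|+\sum_j\mu_j(w),\qquad \|w\|_Y=\|\nabla w\|+\sup_j\mu_j(w).$$
Then $\|w\|_{\mathcal H}\le\|w\|_Y\le\|w\|_X\le C\|w\|_{H^1}$. A finite-energy function lies in $Y$ if it is $O(|x|^{-1})$ at infinity. It lies in $X$ if it is $O(|x|^{-1}(\log\log|x|)^{-\gamma})$ with $\gamma>1$.

In all statements, $u_0$ takes values in $S^2$ and $v_0=u_0-Q$.

**Theorem 1 (asymptotic stability).** Let $k\ge1$ and $Q\in\mathcal M_k$. There are $\delta,C>0$ such that, if $\|v_0\|_X\le\delta$, then the solution is global and, for some $Q_\infty\in\mathcal M_k$,
$$\sup_t\|u(t)-Q\|_{\mathcal H}\le C\|v_0\|_X,\qquad \|u(t)-Q_\infty\|_{\mathcal H}\to0,\qquad p(Q_\infty)=p(Q).$$
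If also $v_0\in L^2$, then
$$\sup_t\|u(t)-Q\|_{H^1}\le C\|v_0\|_{H^1},\qquad \|u(t)-Q_\infty\|_{H^2}\to0,$$
and there is a curve $U(t)\to Q_\infty$ in $\mathcal M_k$ with
$$\|u(t)-U(t)\|_{L^\infty}+\|\nabla(u(t)-U(t))\|\le C\|v_0\|_{H^1}\frac{\log t}{\sqrt t}\qquad(t\ge2). \tag{1.3}$$

For the next result, set
$$\Lambda(t)=\frac1{2\pi\log t}\int_{1<|z|<\sqrt t}\frac{v_0^h}{z}\,dx .$$

**Theorem 2 (the endpoint in degree one).** Let $Q=W$. There are $\delta,C>0$ such that, if $\|v_0\|_Y\le\delta$, then the solution is global, $\sup_t\|u(t)-W\|_{\mathcal H}\le C\|v_0\|_Y$, and for some $\xi_\infty\in\mathbb C$,
$$\|u(t)-W_{1+\Lambda(t),\,\xi_\infty}\|_{\mathcal H}\to0 .$$
In particular, $u(t)$ converges in $\mathcal H$ if and only if $\Lambda(t)$ converges.

**Theorem 3 (sharpness).** For every $k\ge1$ and $Q\in\mathcal M_k$ there is $\eta_*>0$ with the following properties.

(a) There are smooth data, with $\sup(\langle x\rangle|v_0|+\langle x\rangle^2|\nabla v_0|)$ arbitrarily small, whose solution either leaves the $\eta_*$-ball about $Q$ in $\mathcal H$ or is global and has no limit in $\mathcal H$. For $Q=W$ the second alternative holds.

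(b) There are smooth data $Q+v_0^n$ such that every solution leaves that ball, although $\|v_0^n\|_{\mathcal H}\to0$ and the norm (1.2) of $v_0^n$ tends to zero for every $d<\frac12$.

For $d>\frac12$, the norm (1.2) controls the $H^1$ norm. So Theorem 1 extends the theorem of [DV] to all harmonic maps, to a class of perturbations larger than $H^1$, and to all equations (1.1). It also gives convergence in $L^2$ and every rate $\sigma<\frac12$. Theorems 2 and 3 describe what happens for $d\le\frac12$. We do not claim Theorem 2 for $k\ge2$, or any result for $\alpha=0$.

### Method and credit

Let $q$ be the antiholomorphic derivative of $u$. An $L^2$ estimate for $u-Q$, with $Q$ *not* modulated, gives $q\in L^2_tL^2_x$. The equation for $q$ has a repulsive potential. In two dimensions this improves the local smoothing factor $t^{-1/2}$ to $(\sqrt t\log t)^{-1}$, which is square integrable at infinity. Hence $q$ is integrable in time on bounded sets, and this controls all modulation parameters at once.

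The equation for $q$ is the split Bochner formula used in [LY, SW, HLS]. Its equivariant form underlies [GKT, GNT, BT]. A logarithmic gain near finite-time singularities appears in [HLS]. A logarithmically weakened $L^2$ norm, and an example like that in Theorem 3(b), appear in [BT]. The oscillating example is modelled on [GNT]. Locating a soliton by the first moment of its topological density goes back to [PT].

## 2. Preliminaries

Fix $Q\in\mathcal M_k$. Implicit constants depend only on $Q,\alpha,\beta$. We choose $\eta>0$ small, and then $\delta\ll\eta$.

We use the Sobolev inequalities, for functions vanishing at infinity,
$$\|f\|\lesssim\|\nabla f\|_{L^1},\qquad \|f\|_{L^4}^2\lesssim\|f\|\|\nabla f\|. \tag{2.1}$$
We also use the standard logarithmic bounds, for $\rho\ge2$,
$$\|w\|_{L^2(B_\rho)}\lesssim\rho\sqrt{\log\rho}\,\|w\|_{\mathcal H},\qquad |w(x)-w(y)|\lesssim\sqrt{\log(2+|x-y|)}\,\|\nabla w\|_{H^1}. \tag{2.2}$$
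In particular, multiplication by $\langle x\rangle^{-s}$ is compact from $\mathcal H$ to $L^2$ when $s>1$.

**Local theory.** We take as known the local theory of Struwe [St], extended to $\beta\ne0$ in [GH, Ha]. Finite-energy data have a unique maximal solution on $[0,T_+)$ such that, for $T<T_+$,
$$u-u_0\in C([0,T];H^1),\qquad \nabla^2u\in L^2((0,T)\times\mathbb R^2).$$
It is smooth for $t>0$, and $t^{(n-1)/2}\|\nabla^nu(t)\|$ is bounded on $(0,T]$ for every $n\ge1$. If $T_+<\infty$, then $\int_0^{T_+}\|\nabla u\|_{L^4}^4\,dt=\infty$.

Those papers treat compact domains. The same argument applies on $\mathbb R^2$. One approximates $u_0$ in $u_0+H^1$ by projected mollifications, and uses the local energy inequality, the estimates
$$\tfrac d{dt}\|\nabla^nu\|^2+\alpha\|\nabla^{n+1}u\|^2\le C_n\|\nabla u\|_{L^4}^4\|\nabla^nu\|^2\qquad(n\ge2),$$
and the analogous $L^2$ estimate for differences of solutions.

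**Nearby harmonic maps.** Let $Q_a=\Sigma(c+P/S)$. Here $a\in\mathbb C^{2k+1}=\mathbb R^{4k+2}$ is small, and lists $c$ together with the deviations of the coefficients of $P,S$ from those of $Q$. This is a smooth family of maps on the Riemann sphere, so
$$|\nabla Q_a|\lesssim\langle x\rangle^{-2},\qquad |Q_a-Q_{a'}|+\langle x\rangle^2|\nabla(Q_a-Q_{a'})|\lesssim|a-a'|. \tag{2.3}$$

**Covariant notation.** Put $g^\top=g-(g\cdot u)u$ and $u_j=\partial_ju$. For tangent fields $\psi$ along $u$, let $J\psi=\psi\times u$ and $D_j\psi=(\partial_j\psi)^\top$, for $j\in\{1,2,t\}$. Then $J$ commutes with $D_j$, and
$$[D_i,D_j]\psi=(\psi\cdot u_j)u_i-(\psi\cdot u_i)u_j=-(Ju_i\cdot u_j)J\psi .$$
Define
$$D=D_1-JD_2,\quad \bar D=D_1+JD_2,\quad q=u_1+Ju_2,\quad \omega=Ju_1\cdot u_2,\quad \zeta=\alpha+\beta J .$$
The maps $Q_a$ satisfy $q=0$. The formal adjoint of $D$ is $-\bar D$. With $\Delta^u=D_1^2+D_2^2$, we have
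$$\tau=Dq,\qquad 2\omega=|\nabla u|^2-|q|^2,\qquad \bar DD=\Delta^u-\omega,\qquad D\bar D=\Delta^u+\omega. \tag{2.4}$$
For finite-energy maps, $\frac1{4\pi}\int\omega$ is an integer, and it equals $k$ for $Q_a$. For two sphere-valued maps $u,U$, with $w=u-U$,
$$|\omega(u)-\omega(U)|\lesssim|\nabla w|^2+|\nabla U||\nabla w|+|\nabla U|^2|w|. \tag{2.5}$$

Along (1.1),
$$u_t=D(\zeta q),\qquad D_tq=\zeta\bar D\tau,\qquad D_t\tau=\zeta D\bar D\tau+O(|\tau||\nabla u||q|), \tag{2.6}$$
where the error term is $[D_t,D]q$. In particular,
$$\tfrac d{dt}\|q\|^2=-2\alpha\|\tau\|^2. \tag{2.7}$$

**Lemma 2.1.** Let $u$ solve (1.1). For $g\in C_c^\infty(\mathbb R^2;\mathbb R^3)$,
$$\frac d{dt}\int g\cdot u=-\int(\partial_1g+\partial_2g\times u)\cdot\zeta q+\alpha\int(g\cdot u)|q|^2. \tag{2.8}$$
Let $v=u-Q$, and let $\phi(x)\ge0$ be bounded and Lipschitz with $\phi v_0,\ |\nabla\phi|v_0\in L^2$. Then
$$\frac12\frac d{dt}\|\phi v\|^2+\alpha\|\phi q\|^2\lesssim\int\phi^2|v|^2\big(|q|^2+|\nabla Q||q|\big)+\int\phi|\nabla\phi||v||q|. \tag{2.9}$$
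The same holds with any fixed $Q_a$ in place of $Q$.

*Proof.* For any field $g$,
$$\bar Dg^\top=(\partial_1g+\partial_2g\times u)^\top-(g\cdot u)q .$$
Since $u_t=D(\zeta q)$, integration by parts gives (2.8).

Next, $v^\top=-Q^\top$, $Q\cdot u=1-\frac12|v|^2$ and $\partial_1Q+\partial_2Q\times Q=0$. Hence
$$\bar Dv^\top=(1-\tfrac12|v|^2)q-(\partial_2Q\times v)^\top .$$
The last term is quadratic in $v$. Indeed, the cross product of two tangent vectors is normal, while the normal components of the two factors are $\partial_2Q\cdot u=\partial_2Q\cdot v$ and $v\cdot u=\frac12|v|^2$. Thus $|(\partial_2Q\times v)^\top|\le2|\nabla Q||v|^2$. Now (2.9) follows from
$$\tfrac12\tfrac d{dt}\|\phi v\|^2=-\int\bar D(\phi^2v^\top)\cdot\zeta q.\qquad\square$$

## 3. Estimates at a fixed time

Let $Z_i=\partial_{a_i}Q_a|_{a=0}$ for $1\le i\le4k+2$. These are holomorphic sections of $Q^*TS^2$ over the Riemann sphere. They are linearly independent over $\mathbb R$, because $P$ and $S$ are coprime. This line bundle has degree $2k$, so the $Z_i$ form a real basis of its holomorphic sections.

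Fix $0\le\chi_0\in C_c^\infty(B_1)$, not identically zero, and put $g_i=\chi_0Z_i$. The matrix $(\int g_i\cdot Z_j)$ is positive definite. By the inverse function theorem, each $u$ near $Q$ in $\mathcal H$ has a unique small parameter $a(u)$ with
$$\int g_i\cdot(u-Q_{a(u)})=0\quad\text{for all }i. \tag{3.1}$$
It is a smooth function of the numbers $\int g_i\cdot u$, and $|a(u)|\lesssim\|u-Q\|_{L^2(B_1)}$.

The next lemma is a version of the rigidity estimates in [BMS, DSW].

**Lemma 3.1.** There is $\eta_0>0$ such that every $u:\mathbb R^2\to S^2$ with $\|u-Q\|_{\mathcal H}\le\eta_0$ satisfies
$$\|u-Q_{a(u)}\|_{\mathcal H}\lesssim\|q\|\le\|\nabla(u-Q)\| .$$

*Proof.* By (2.5), $\int\omega(u)=4\pi k$, so $\|q\|^2=\|\nabla u\|^2-\|\nabla Q_a\|^2$. Let $w=u-Q_a$. Using $-\Delta Q_a=|\nabla Q_a|^2Q_a$ and $Q_a\cdot w=-\frac12|w|^2$, we get
$$\|\nabla w\|^2=\|q\|^2+\int|\nabla Q_a|^2|w|^2. \tag{3.2}$$
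Taking $a=0$ gives the second inequality.

Suppose the first fails. Then there are $u_n\to Q$ in $\mathcal H$ such that $w_n=u_n-Q_{a(u_n)}$ satisfies $\|q(u_n)\|/\|w_n\|_{\mathcal H}\to0$. Along a subsequence, $w_n/\|w_n\|_{\mathcal H}\rightharpoonup\psi$ in $\mathcal H$. By (3.2) and the compactness noted after (2.2), $\psi\ne0$ and
$$\|\nabla\psi\|^2\le\int|\nabla Q|^2|\psi|^2 .$$
Also $\psi\cdot Q=0$, because $Q_{a(u_n)}\cdot w_n=-\frac12|w_n|^2$.

Take covariant derivatives along $Q$. Since $Q$ is conformal, $|\nabla\psi|^2=\sum_j|D_j\psi|^2+\frac12|\nabla Q|^2|\psi|^2$. By (2.4) and the density of compactly supported sections in $\mathcal H$,
$$\|\bar D\psi\|^2=\|\nabla\psi\|^2-\int|\nabla Q|^2|\psi|^2\le0 .$$
So $\psi$ is holomorphic. It is square integrable on the Riemann sphere, so its singularity at $\infty$ is removable. Thus $\psi$ is a combination of the $Z_i$, and (3.1) forces $\psi=0$. This is a contradiction. $\square$

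For the rest of this section, $u:\mathbb R^2\to S^2$ has $\nabla u\in H^n$ for all $n$, and $v=u-Q$ satisfies $\|v\|_{\mathcal H}\le\eta\le\eta_0/2$. In particular $\|q\|\le\eta$.

**Lemma 3.2.** The following estimates hold.

(a) $\|\nabla|q|\|+\||\nabla u||q|\|\lesssim\|\tau\|$.

(b) $\|\nabla u\|^2_{L^4(|x|>r)}\lesssim\|\tau\|+\langle r\rangle^{-1}$ for $r\ge0$.

(c) For $r\ge1$ and $\Omega=B_{2r}\setminus B_r$,
$$\|v\|_{L^\infty(\Omega)}+\|\nabla v\|_{L^2(\Omega)}\lesssim r\|\tau\|_{L^2(B_{4r})}+r^{-1}\|v\|_{L^2(B_{4r})}.$$

(d) $\|\nabla^2(u-Q_a)\|\lesssim\|\tau\|+\|u-Q_a\|_{\mathcal H}$ when $|a|\lesssim\eta$.

*Proof.* By (2.4),
$$\|\tau\|^2=\sum_j\|D_jq\|^2+\tfrac12\||\nabla u||q|\|^2-\tfrac12\|q\|_{L^4}^4 .$$
We have $|\nabla|q||^2\le\sum_j|D_jq|^2$ and $\|q\|_{L^4}^4\lesssim\eta^2\|\nabla|q|\|^2$. This gives (a).

For the other parts, note that
$$|\Delta v|\le|\tau|+|\nabla v|^2+2|\nabla Q||\nabla v|+|\nabla Q|^2|v| .$$
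Let $0\le\chi\le1$ be smooth, with $|\nabla\chi|+|\nabla Q|\lesssim\langle r\rangle^{-1}$ on its support. Integration by parts and (2.1) give
$$\|\chi^2\nabla^2v\|\lesssim\|\chi^2\Delta v\|+\langle r\rangle^{-1}\|\chi\nabla v\|,$$
$$\|\chi\nabla v\|_{L^4}^2\lesssim\|\nabla(\chi^2|\nabla v|^2)\|_{L^1}\lesssim\eta\big(\|\chi^2\nabla^2v\|+\langle r\rangle^{-1}\|\chi\nabla v\|\big).$$
For small $\eta$ it follows that
$$\|\chi^2\nabla^2v\|+\|\chi\nabla v\|_{L^4}^2\lesssim\|\chi^2\tau\|+\langle r\rangle^{-1}\|\chi\nabla v\|+\|\chi^2|\nabla Q|^2v\|. \tag{3.3}$$

For (b), take $\chi=0$ on $B_{r/2}$ and $\chi=1$ outside $B_r$, or $\chi\equiv1$ if $r\le1$. For (d), take $\chi\equiv1$ and $r=0$, and run the same argument with $Q_a$ in place of $Q$.

For (c), take $\chi=1$ on $\Omega$, supported in $B_{4r}\setminus B_{r/2}$. Integration by parts gives
$$\|\chi\nabla v\|^2\lesssim\|v\|_{L^2(B_{4r})}\big(\|\chi^2\nabla^2v\|+r^{-1}\|\chi\nabla v\|\big).$$
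With (3.3) and Young's inequality, this bounds $r\|\chi^2\nabla^2v\|+\|\chi\nabla v\|$ by the right side of (c). The rescaled embedding $H^2\subset L^\infty$ on $\Omega$ finishes the proof. $\square$

For $1\le R\le\infty$, let $\phi_R=\langle x/R\rangle^{-1/4}$, with $\phi_\infty=1$. These weights increase with $R$ and satisfy $|\nabla\phi_R|\le\phi_R/R$. Put
$$A_0=\|\phi_Rq\|,\qquad A_1=\|\phi_R\tau\|,\qquad A_2=\|\phi_R\bar D\tau\|,\qquad \ell=\|\phi_1q\|_{L^\infty}.$$

**Lemma 3.3 (logarithmic gain).** For $r>0$ and $R=\langle r\rangle$,
$$\ell\lesssim\frac{M}{\log(2+r)},\qquad\text{where } M=r^{-1}A_0+rA_2 .$$

*Proof.* Let $f=|q|$ and $\phi=\phi_R$. By (2.4), $\Delta^uq=\bar D\tau+\omega q$. Kato's inequality gives, weakly,
$$-\Delta f+\tfrac12|\nabla u|^2f\le h:=|\bar D\tau|+\tfrac12f^3. \tag{3.4}$$

*The cubic term.* Let $N=\|\phi f^3\|$, so that $\|\phi f^2\|^2\le A_0N$. Testing (3.4) with $\phi^2f^3$ gives
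$$\|\phi f\nabla f\|^2\lesssim N(A_2+N+R^{-2}A_0).$$
By (2.1),
$$N^2\lesssim\|f\|^2\big(\|\phi f\nabla f\|^2+R^{-2}\|\phi f^2\|^2\big)\lesssim\eta^2N(A_2+N+R^{-2}A_0).$$
Hence $N\lesssim A_2+R^{-2}A_0$, and so $r\|\phi h\|\lesssim M$.

*A bound without gain.* Since $-\Delta f\le h$, the mean value inequality gives
$$f(x)\lesssim r^{-1}\|f\|_{L^2(B_r(x))}+r\|h\|_{L^2(B_r(x))}.$$
On $B_r(x)$ the weight $\phi$ is comparable to $\phi(x)$, so $\phi f\lesssim M$ everywhere. This proves the lemma for $r\le4$.

Now let $r>4$ and $\rho=\sqrt r$. Outside $B_\rho$ we have $\phi_1\lesssim r^{-1/8}\phi$, so only $B_\rho$ remains. On $\overline B_\rho$ we have $f\lesssim M$ and $\|h\|_{L^2(B_\rho)}\lesssim M/r$.

*The barrier.* Let $V=\mathbf 1_{B_1}\min(1,\frac12|\nabla u|^2)$. Since $Q$ is nonconstant on $B_1$ and $\|\nabla v\|\le\eta$, we have $\int V\gtrsim1$. Therefore
$$\Psi(x)=2+\frac1{2\pi}\int\log|x-y|\,V(y)\,dy$$
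satisfies $\Psi\ge1$, $\Psi\simeq\log(2+|x|)$ and $(-\Delta+V)\Psi=V(\Psi-1)\ge0$.

Let $F$ solve $-\Delta F=h$ in $B_\rho$ with zero boundary values. Then $0\le F\lesssim\rho\|h\|_{L^2(B_\rho)}\lesssim M/\sqrt r$. The maximum principle for $-\Delta+V$ yields
$$f\le F+CM\Psi/\log r\quad\text{in }B_\rho .$$
Since $\phi_1\Psi$ is bounded, the lemma follows. $\square$

**Lemma 3.4.** For $1\le R\le\infty$,
$$\int\phi_R^2|\tau|^2|\nabla u||q|\lesssim\ell A_1^2+\|\tau\|A_1\big(A_2+(\|\tau\|+R^{-1})A_1\big).$$

*Proof.* Assume $A_1>0$ and put $\kappa=A_2/A_1+\|\tau\|+R^{-1}$. Let $\psi=\chi\phi_R\tau$, where $\chi$ is the cutoff used for Lemma 3.2(b). By (2.4), that lemma and (2.1),
$$\|\nabla|\psi|\|^2\le\|\bar D\psi\|^2+\int\omega|\psi|^2\lesssim(\kappa+\langle r\rangle^{-1})^2A_1^2+(\kappa+\langle r\rangle^{-1})A_1\|\nabla|\psi|\| .$$
Using (2.1) again,
$$\|\phi_R\tau\|^2_{L^4(|x|>r)}\lesssim(\kappa+\langle r\rangle^{-1})A_1^2\qquad(r\ge0). \tag{3.5}$$

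Let $\Omega_0=B_1$ and $\Omega_n=B_{2^n}\setminus B_{2^{n-1}}$ for $n\ge1$. Then $\||\nabla u||q|\|_{L^2(\Omega_n)}\lesssim2^{n/4}\ell$. By (3.5), the sets with $2^{-n}>\kappa$ contribute at most $C\sum_n2^{-3n/4}\ell A_1^2$ to the integral. By (3.5) and Lemma 3.2(a), the union of the remaining sets contributes at most $C\kappa A_1^2\|\tau\|$. $\square$

## 4. The a priori estimate

Let $u$ solve (1.1). Put $v=u-Q$, $\varepsilon=\|v_0\|_Y$ and
$$K(R)=\|\nabla v_0\|+\|\phi_Rv_0\| .$$
For $i>j$ we have $\phi_{R_j}\le R_i^{-1/8}$ on $B_{R_{i+1}}\setminus B_{R_i}$. Thus $K(R_j)\lesssim2^{j/2}\mu_{j+1}(v_0)+\varepsilon$, and so
$$K(R)\lesssim\varepsilon\sqrt{\log(2+R)},\qquad \sum_j2^{-j/2}K(R_j)\lesssim\|v_0\|_X. \tag{4.1}$$

In this section and the next we assume, for some $T<T_+$,
$$\varepsilon\le\delta,\qquad \sup_{0\le t\le T}\|v(t)\|_{\mathcal H}\le\eta. \tag{H}$$
By (2.7) and Lemma 3.1, $\|q(t)\|\le\|\nabla v_0\|\le\varepsilon$ and $\int_0^T\|\tau\|^2\lesssim\varepsilon^2$.

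**Proposition 4.1.** Assume (H). For $0<t\le T$ and $\sqrt{1+t}\le R\le\infty$,
$$\sup_{s\le t}\|\phi_Rv(s)\|+\Big(\int_0^t\|\phi_Rq\|^2\Big)^{1/2}+\sqrt t\,\|\phi_Rq(t)\|+t\|\phi_R\tau(t)\|\lesssim K(R). \tag{4.2}$$
Moreover,
$$\int_0^{\min(T,3)}\ell\lesssim\|\nabla v_0\|,\qquad \int_s^t\ell\lesssim\frac1{\sqrt{\log s}}\Big(\int_{s/8}^t\|\phi_Rq\|^2\Big)^{1/2}\quad(2\le s\le t). \tag{4.3}$$

*Proof.* We first assume in addition that
$$\int_{t/2}^t\ell\le1\quad\text{for all }t\le T. \tag{4.4}$$

*Step 1: smoothing.* Use (2.6), integrate by parts, and apply Lemma 3.4 and Young's inequality. For fixed $R$ this gives
$$(A_0^2)'+\alpha A_1^2\lesssim R^{-2}A_0^2,\qquad (A_1^2)'+\alpha A_2^2\lesssim(\ell+\|\tau\|^2+R^{-2})A_1^2. \tag{4.5}$$
If $R^2\ge t$, the coefficients on the right have bounded integrals over $[t/8,t]$.

Set $G_R(t)^2=\int_{t/8}^{t/4}A_0^2$. Apply Gronwall's inequality to the first estimate, starting from a time in $[t/8,t/4]$ at which $A_0^2$ is at most its mean. We obtain
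$$\sup_{[t/4,t]}A_0^2+\int_{t/4}^tA_1^2\lesssim G_R(t)^2/t. \tag{4.6}$$
Treat the second estimate in the same way, starting in $[t/4,t/2]$:
$$A_1(t)^2+\int_{t/2}^tA_2^2\lesssim G_R(t)^2/t^2. \tag{4.7}$$
Now apply Lemma 3.3 with $r=\sqrt t$ and $R=\sqrt{1+t}$ at each time in $[t/2,t]$. By (4.6) and (4.7),
$$\int_{t/2}^t\ell\lesssim\frac{G_R(t)}{\log(2+t)}. \tag{4.8}$$
By monotonicity, (4.8) also holds for all larger $R$.

*Step 2: summation.* Since $G_R(t)\le\sqrt t\,\|\nabla v_0\|$, dyadic summation gives the first bound in (4.3). For the second, sum (4.8) over the times $2^{-n}t>s$ and use the Cauchy–Schwarz inequality. The intervals defining $G_R(2^{-n}t)$ do not overlap, and
$$\sum_{n:\,2^{-n}t>s}\log^{-2}(2+2^{-n}t)\lesssim1/\log s .$$

*Step 3: the $L^2$ estimate.* Use (2.9) with $\phi=\phi_R$, and put $y=\|\phi v\|$. We may assume $K(R)<\infty$. By $|v|\le2$, (2.1) and Lemma 3.2(a),
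$$\int\phi^2|v|^2|q|^2\le2y\,\|\phi|q|^2\|\lesssim y\,\|\nabla(\phi|q|^2)\|_{L^1}\lesssim yA_0(\|\tau\|+R^{-1}).$$
By (2.2) and (2.3),
$$\int\phi^2|v|^2|\nabla Q||q|\lesssim\ell\,y\,\|\langle x\rangle^{-7/4}v\|\lesssim\eta\,\ell\,y .$$
The last term of (2.9) is at most $R^{-1}yA_0$. Hence
$$(y^2)'+\alpha A_0^2\lesssim(\|\tau\|^2+R^{-2})y^2+\eta\,\ell\,y .$$
Let $N=\sup_{[0,t]}y+(\int_0^tA_0^2)^{1/2}$. By (4.3), $\int_0^t\ell\lesssim\|\nabla v_0\|+N$. Gronwall's inequality gives
$$N^2\lesssim y(0)^2+\eta N(\|\nabla v_0\|+N).$$
For small $\eta$ this implies $N\lesssim K(R)$. Together with (4.6) and (4.7), it proves (4.2).

*Step 4: removing (4.4).* By (4.8), (4.2) and (4.1), assumption (4.4) implies the stronger bound $\int_{t/2}^t\ell\le C\varepsilon\le\frac12$. The local theory gives $\ell(t)=O(t^{-1/2})$ on $(0,T]$. So $\int_{t/2}^t\ell$ is continuous in $t$ and tends to $0$ as $t\to0$. A continuity argument proves (4.4). $\square$

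From now on $\eta$ is fixed. Apply (4.3) and (4.2) on the intervals $[R_j,R_{j+1}]\cap[0,t]$, with $R=R_{j+1}$, and use (4.1). This gives
$$\int_0^t\ell\lesssim\min\big\{\|v_0\|_X,\ \varepsilon\log\log(10+t)\big\}\qquad(t\le T). \tag{4.9}$$
Write $a(t)=a(u(t))$. Formula (2.8) with $g=g_i$, and Lemma 3.1, give
$$|a(0)|\lesssim\varepsilon,\qquad |\dot a|\lesssim\ell,\qquad \|v(t)\|_{\mathcal H}\lesssim|a(t)|+\varepsilon. \tag{4.10}$$

**Corollary 4.2.** If (H) holds for all $T<T_+$, then $T_+=\infty$ and $\|u(t)-Q_{a(t)}\|_{\mathcal H}\to0$.

*Proof.* Lemma 3.2(b) gives $\|\nabla u\|_{L^4}^4\lesssim1+\|\tau\|^2$, so $T_+=\infty$. By Lemma 3.1 it remains to show $\|q(t)\|\to0$.

Estimates (4.2) and (4.1) with $R=t$ give $\|q(t)\|_{L^2(B_t)}\to0$. Let $\chi$ vanish on $B_{t/2}$ and equal $1$ outside $B_t$, with $|\nabla\chi|\lesssim1/t$. By (2.6),
$$\tfrac d{ds}\|\chi q(s)\|^2\lesssim\||\nabla\chi|q\|^2\lesssim t^{-2}.$$
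So $\|\chi q(t)\|^2\le\|q(0)\|^2_{L^2(|x|>t/2)}+C/t\to0$. $\square$

## 5. The motion of the residue

Write $Q_{a(t)}=\Sigma(c(t)+P_t/S_t)$, and let $U(t)=\Sigma(P_t/S_t)\in\mathcal M_k$. Put
$$b=\varepsilon+\sup_{[0,T]}|a|,\qquad r=\sqrt t,\qquad L=\log t,\qquad t_1=10^6 .$$
Under (H) we have $b\lesssim\eta$. By the Cauchy–Schwarz inequality, for $t\ge t_1$,
$$|\Lambda(t)|\lesssim\mu_j(v_0)\le\varepsilon\quad\text{when }R_{j-1}<r\le R_j. \tag{5.1}$$

**Proposition 5.1.** Assume (H) and $t_1\le t\le T$. Then $u(t)-U(t)$ agrees on $B_r$ with a function $w$ such that
$$\|w\|_{\mathcal H}+|c(t)|\lesssim bL/r. \tag{5.2}$$
Moreover,
$$|p(U(t))-p(Q)-\Lambda(t)|\lesssim b\,\frac{\log L}{\sqrt L}. \tag{5.3}$$

*Proof.* Take $R=\sqrt{1+t}$. Then $\phi_R\simeq1$ on $B_{4r}$ and $K(R)\lesssim\varepsilon\sqrt L$.

*Step 1: localisation.* Let $\Omega=B_{2r}\setminus B_r$. By Lemma 3.2(c) and (4.2), at time $t$,
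$$\|q\|_{L^2(B_r)}+\|v\|_{L^\infty(\Omega)}+\|\nabla v\|_{L^2(\Omega)}\lesssim\varepsilon\sqrt L/r .$$
Let $\chi$ be a standard cutoff equal to $1$ on $B_r$ and supported in $B_{2r}$. Define $\tilde u=(Q+\chi v)/|Q+\chi v|$. This map equals $u$ on $B_r$ and $Q$ outside $B_{2r}$. It satisfies
$$\|\tilde u-Q\|_{\mathcal H}\le\eta+C\varepsilon\le\eta_0,\qquad \|q(\tilde u)\|\lesssim\varepsilon\sqrt L/r,\qquad a(\tilde u)=a(t).$$
Lemma 3.1 gives $\|\tilde u-Q_{a(t)}\|_{\mathcal H}\lesssim\varepsilon\sqrt L/r$. By (2.2), $\|\tilde u-Q_{a(t)}\|_{L^2(B_{4r})}\lesssim\varepsilon L$.

On $B_{4r}\setminus B_{2r}$, (2.3) gives $\tilde u-Q_{a(t)}=\Sigma(0)-\Sigma(c(t))+O(b/r)$. Hence $|c(t)|\lesssim bL/r$, and (5.2) holds with $w=\tilde u-U(t)$.

*Step 2: an almost conserved quantity.* Let $e_3=(0,0,1)$. For $\nu\in\mathbb C$ with $|\nu|=1$, set $g=(\nu/\bar z,0)$. Away from the origin,
$$g\cdot e_3=0,\qquad \partial_1g+\partial_2g\times e_3=0,\qquad g\cdot v=\operatorname{Re}(\bar\nu\,v^h/z).$$
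Now let $\chi=1$ on $\{1\le|x|\le r\}$, supported in $\{\frac12\le|x|\le2r\}$, with $|\nabla\chi|\lesssim|x|^{-1}$. Apply (2.8) to $\chi g$. Using $|u-e_3|\lesssim\langle x\rangle^{-1}+|v|$, $|q|\le\ell\langle x\rangle^{1/4}$ and $\|q\|\le1$, we get, for $s\le t$,
$$\begin{aligned}\Big|\frac d{ds}\int\chi g\cdot u\Big|&\lesssim\int\frac{|\nabla\chi||q|}{|x|}+\int\chi|u-e_3|\Big(\frac{|q|}{|x|^2}+\frac{|q|^2}{|x|}\Big)\\&\lesssim r^{-1}\|\phi_Rq\|+\ell\,(1+\|\phi_Rv\|).\end{aligned}$$
By (4.2) and (4.9), the integral over $[0,t]$ is $O(\varepsilon\sqrt L\log L)$. At times $0$ and $t$, the two transition annuli contribute $O(\varepsilon\sqrt L)$ to $\int\chi g\cdot v$. Therefore
$$\int_{1<|z|<r}\frac{v^h(t)}z\,dx=2\pi L\Lambda(t)+O(\varepsilon\sqrt L\log L). \tag{5.4}$$

*Step 3: evaluation.* Let $\rho=r/L^2\ge2$. By (4.2) and the Cauchy–Schwarz inequality, the region $\rho<|z|<r$ contributes $O(\varepsilon\sqrt{L\log L})$ to the left side of (5.4).

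On $B_\rho$, write $v=w+(U-Q)$. By (2.2) and (5.2),
$$\int_{1<|z|<\rho}\frac{|w|}{|z|}\lesssim\rho L\|w\|_{\mathcal H}\lesssim b .$$
Taylor expansion at $z=\infty$ gives $(U-Q)^h=2(p(U)-p(Q))/\bar z+O(b|z|^{-2})$ for $|z|\ge1$. So $U-Q$ contributes
$$4\pi(p(U)-p(Q))\log\rho+O(b)=2\pi L\,(p(U)-p(Q))+O(b\log L).$$
Comparing with (5.4) proves (5.3). $\square$

## 6. Proofs of the theorems

### Proof of Theorem 1

*Convergence in $\mathcal H$.* Under (H), estimates (4.9) and (4.10) give $\|v(t)\|_{\mathcal H}\le C\|v_0\|_X\le\eta/2$ if $\delta$ is small. By continuity, (H) holds for all $T<T_+$, and Corollary 4.2 applies.

Since $\int_0^\infty\ell<\infty$, $a(t)$ has a limit $a_\infty$. Hence $u(t)\to Q_\infty:=Q_{a_\infty}$ in $\mathcal H$. By (5.2), $c(t)\to0$, so $Q_\infty\in\mathcal M_k$ and $U(t)\to Q_\infty$. By (5.1), $\Lambda(t)\to0$. Then (5.3) gives $p(Q_\infty)=p(Q)$.

*Convergence in $L^2$.* Suppose $\varepsilon_1:=\|v_0\|_{H^1}<\infty$. Taking $R=\infty$ in (4.2) gives
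$$\|v(t)\|+\Big(\int_0^\infty\|q\|^2\Big)^{1/2}+\sqrt t\,\|q(t)\|+t\|\tau(t)\|\lesssim\varepsilon_1. \tag{6.1}$$
This proves the $H^1$ bound. By Fatou's lemma $Q_\infty-Q\in L^2$, so $v_\infty=u-Q_\infty$ is bounded in $L^2$.

The function $\|q(t)\|$ is nonincreasing and square integrable. Using also (4.3) and (4.10), we get
$$\sqrt t\,\|q(t)\|\to0,\qquad \sqrt{\log t}\,|a(t)-a_\infty|\to0. \tag{6.2}$$

Fix $n\ge1$ and let $\rho=n\sqrt t$. Apply (2.9) to $v_\infty$ on $[0,t]$, with a cutoff that vanishes on $B_{\rho/2}$ and equals $1$ outside $B_\rho$. By (6.1) and (4.9), the function $|v_\infty|^2(|q|^2+|\nabla Q_\infty||q|)$ is integrable on $(0,\infty)\times\mathbb R^2$. So its integral over $\{|x|>\rho/2\}$ tends to zero as $t\to\infty$, as does the contribution of the initial data. The last term of (2.9) contributes $O(\varepsilon_1^2\sqrt t/\rho)$. Thus
$$\limsup_{t\to\infty}\|v_\infty(t)\|^2_{L^2(|x|>\rho)}\lesssim\varepsilon_1^2/n. \tag{6.3}$$

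In the interior, write $v_\infty=(u-Q_{a(t)})+(Q_{a(t)}-Q_\infty)$. Apply Poincaré's inequality and Lemma 3.1 to the first term. By (2.3), the second differs from its value at infinity by $O(|a(t)-a_\infty|\langle x\rangle^{-1})$. So there is a constant vector $m(t)$ with
$$\|v_\infty-m(t)\|_{L^2(B_{2\rho})}\lesssim\rho\|q(t)\|+\sqrt{\log\rho}\,|a(t)-a_\infty| .$$
The right side tends to $0$ by (6.2). A constant has comparable $L^2$ norms on $B_{2\rho}$ and on $B_{2\rho}\setminus B_\rho$. Hence
$$\|v_\infty\|_{L^2(B_{2\rho})}\lesssim\|v_\infty\|_{L^2(|x|>\rho)}+o(1).$$
Use (6.3) and let $n\to\infty$ to obtain $\|v_\infty(t)\|\to0$. Lemma 3.2(d) and (6.1) upgrade this to convergence in $H^2$.

*The rate.* Let $t\ge2$ and $w=u(t)-Q_{a(t)}$. Lemma 3.1, Lemma 3.2(d) and (6.1) give $\|\nabla w\|_{H^1}\lesssim\varepsilon_1/\sqrt t$. Since $b\lesssim\varepsilon_1$, we also have
$$|c(t)|\lesssim\varepsilon_1t^{-1/2}\log t .$$
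This follows from (5.2) for $t\ge t_1$, and from $|c|\le b$ for $t\le t_1$.

Given $x$, the set $B_{2t}(x)\setminus B_t$ has area at least $3\pi t^2$. By (6.1) it contains a point $y$ with $|v(y)|\lesssim\varepsilon_1/t$. By (2.3), $|w(y)|\lesssim\varepsilon_1/t+|c(t)|$. Then (2.2) gives $|w(x)|\lesssim\varepsilon_1t^{-1/2}\log t$. Replacing $Q_{a(t)}$ by $U(t)$ costs $O(|c(t)|)$ in both norms, which proves (1.3). $\square$

### Proof of Theorem 2

Here $U(t)=W_{p(t),\xi(t)}$ and $|a|\simeq|c|+|p-1|+|\xi|$. Assume (H). Proposition 5.1 controls $c$ and $p$. We control $\xi$ through the first moment of $\omega$.

*Step 1: an evolution inequality.* Direct computation gives
$$\omega_t=\partial_1(Ju_t\cdot u_2)+\partial_2(Ju_1\cdot u_t),\qquad \tau\cdot u_j=\sum_i\partial_i\Theta_{ij},$$
where $\Theta_{ij}=u_i\cdot u_j-\frac12|\nabla u|^2\delta_{ij}$ is the stress tensor. It satisfies $|\Theta|\lesssim|\nabla u||q|$, because $\Theta_{12}=q\cdot u_2$ and $\Theta_{11}=-\Theta_{22}=\frac12q\cdot(u_1-Ju_2)$.

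For $\varphi\in C_c^\infty(\mathbb R^2)$,
$$\frac d{dt}\int\varphi\,\omega=\int(\alpha\tau+\beta J\tau)\cdot(\partial_1\varphi\,Ju_2-\partial_2\varphi\,Ju_1).$$
In the $\alpha$ term, substitute $Ju_2=q-u_1$ and $Ju_1=Jq+u_2$. In the $\beta$ term, use $J\tau\cdot Ju_j=\tau\cdot u_j$. Integrating by parts, we find
$$\Big|\frac d{dt}\int\varphi\,\omega\Big|\lesssim\int\big(|\nabla^2\varphi||\nabla u||q|+|\nabla\varphi||\tau||q|\big). \tag{6.4}$$

*Step 2: the centre.* Let $2t_1\le t\le T$ and $s\in[t/2,t]$. Take $\varphi=x_j\chi(x/r)$, where $\chi$ is radial, equal to $1$ on $B_{1/4}$ and supported in $B_{1/2}$. The density $\omega(U(s))$ is radial about $\xi(s)$ and has mass $4\pi$. By (2.3) it differs from the radial function $\omega(W)$ by $O(b\langle x\rangle^{-4})$. Hence
$$\int\varphi\,\omega(U(s))=4\pi\xi_j(s)+O(b/r).$$

Let $w$ be given by (5.2) at time $s$; note that $B_{r/2}\subset B_{\sqrt s}$. By (2.5) and (2.2),
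$$\int|\varphi|\,|\omega(u(s))-\omega(U(s))|\lesssim r\|w\|_{\mathcal H}^2+\sqrt L\,\|w\|_{\mathcal H}\lesssim bL^2/r .$$

The function $\nabla^2\varphi$ is $O(1/r)$ and is supported in $\{r/4\le|x|\le r/2\}$. On this annulus, (5.2) bounds the $L^2$ norm of $\nabla u(s)$ by $CL/r$. By (4.2), the right side of (6.4) is therefore $O(\varepsilon L^{3/2}r^{-3})$ throughout $[t/2,t]$. Integrating in time gives
$$|\xi(t)-\xi(s)|\lesssim b\,\frac{\log^2t}{\sqrt t}\qquad(t/2\le s\le t). \tag{6.5}$$

*Step 3: closing the argument.* Let $t_*\ge2t_1$. For $t\le t_*$, use (4.9) and (4.10). For $t\ge t_*$, use (5.1)–(5.3) and sum (6.5) over dyadic intervals. This gives
$$b\le C\varepsilon\log\log t_*+Cb\Big(\frac{\log\log t_*}{\sqrt{\log t_*}}+\frac{\log^2t_*}{\sqrt{t_*}}\Big),$$
with $C$ independent of $t_*$ and $T$. Fix $t_*$ so large that the last term is at most $b/2$. Then $b\lesssim\varepsilon$, and (4.10) gives $\|v(t)\|_{\mathcal H}\le C\varepsilon\le\eta/2$ for small $\delta$.

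By continuity, (H) holds for all $T<T_+$. By Corollary 4.2, the solution is global and $u(t)-Q_{a(t)}\to0$ in $\mathcal H$. Finally, (5.2), (5.3) and (6.5) show that $c(t)\to0$, that $p(t)-1-\Lambda(t)\to0$, and that $\xi(t)$ converges. $\square$

### Proof of Theorem 3

Let $\gamma>0$ be small. Let $\theta$ be a smooth real function that vanishes on $[0,2]$ and satisfies $|\theta(\rho)|+\rho|\theta'(\rho)|\lesssim\gamma$. Put
$$g=\big(2\theta(|z|)/\bar z,\,0\big),\qquad u_0=\frac{Q+g}{|Q+g|}.$$
Then $\langle x\rangle|v_0|+\langle x\rangle^2|\nabla v_0|\lesssim\gamma$, so $\|v_0\|_Y\le\delta$ for small $\gamma$. Also $v_0=g+O(\gamma|z|^{-2})$, so
$$\Lambda(t)=\frac2{\log t}\int_1^{\sqrt t}\theta(\rho)\frac{d\rho}\rho+o(1).$$
If $\|v(t)\|_{\mathcal H}\le\eta$ throughout the lifespan, then Corollary 4.2 and (5.3) show that the solution is global and
$$p(U(t))=p(Q)+\Lambda(t)+o(1). \tag{6.6}$$
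Let $\chi$ be smooth, equal to $0$ on $[0,2]$ and to $1$ on $[4,\infty)$.

(a) Take $\theta(\rho)=\gamma\chi(\rho)\sin\log\log(\rho^2)$. The substitution $\sigma=\log(\rho^2)$ gives
$$\Lambda(t)=\tfrac\gamma2(\sin\log\log t-\cos\log\log t)+o(1).$$
If the solution stays in the $\eta$-ball, then by (6.6) $a(t)$ has no limit. So $u(t)$ has no limit in $\mathcal H$. For $Q=W$ and small $\gamma$, the solution stays in that ball by Theorem 2.

(b) Fix a small $\gamma$ and take $\theta_n(\rho)=\gamma\chi(\rho/n)$. Then $v_0^n$ vanishes on $B_{2n}$. So $\|v_0^n\|_{\mathcal H}=O(1/n)$, and its norm (1.2) is $O(n^{2d-1})$ for $d<\frac12$.

For each $n$, $\Lambda(t)\to\gamma$. Either the solution leaves the $\eta$-ball, or (6.6) gives $\|v(t)\|_{\mathcal H}\gtrsim|a(t)|\ge\gamma/2$ for large $t$.

Both parts therefore hold with $\eta_*$ a small multiple of $\min(\eta,\gamma)$, where $\gamma$ is the constant fixed in (b). $\square$
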